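\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Affine lines through prescribed points of globally F-regular varieties}
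\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be the complement of a closed subset of codimension at least $2$ in a projective globally $F$-regular variety $X$. We prove that every finite subset of $U$ lies in the image of a morphism $\Aff^1\to U$. Thus any finite set of points of $X$ lies on one irreducible rational curve, and when the points are smooth the curve can be chosen to meet the singular locus at most once. If $X$ has no pluridifferential forms we can also prescribe arbitrary jets at smooth points. We deduce an orbifold version for globally $F$-regular pairs. The results hold in every dimension and every positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Once a variety is known to carry many rational curves, one would like to control where they go. Over $\mathbb{C}$ this problem now has a very strong answer for klt Fano varieties. Following \cite{KMM92} in the smooth case and \cite{KM99} for surfaces, \cite{Xu26,CT26b} show that the smooth locus contains very free rational curves. By \cite{XX26} such a curve can be given prescribed jets at any finite set of smooth points.

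Much of this control comes from deforming and gluing free rational curves. In characteristic $p$ a dominant family of rational curves may have no free member. Even on a rationally connected variety it is then unclear how to move a curve through a special point or away from the singularities.

We study this problem for projective globally $F$-regular varieties. \cite[Theorem 1.1]{JLR26} proves that they are rationally chain connected, extending the results for threefolds in \cite{GLPSTZ15,GNT19,OPTWX26}. Those chains are limits of curves of higher genus, and the construction does not control how they break or how they meet the singular locus.

\subsection{Main results}
An open subset of a variety is \emph{big} if its complement has codimension at least $2$. Our first main result replaces the chain by a single curve, which passes through any number of given points and stays in a given big open subset away from one point of its domain.

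\begin{theorem}\label{theo:main}
Let $X$ be a projective globally $F$-regular variety and let $U\subset X$ be a big open subset. For every finite set $S$ of closed points of $U$ there is a morphism $\Aff^1\to U$ whose image contains $S$.
\end{theorem}

Taking $U=X$, we see that any finite set of points, singular or not, lies on an irreducible rational curve. In particular $X$ is rationally connected. The statement for the smooth locus is of a different nature: it is not a birational property, and it fails for some globally $F$-split rational surfaces (Example \ref{exam:split}).

Following \cite{JLR26}, a projective globally $F$-regular variety is called \emph{superior} if its smooth locus has no non-zero sections of $\Omega^{\otimes j}$ for $j\geq 1$. Our second main result shows that on these varieties one can interpolate to any order.

\begin{theorem}\label{theo:jets}
Let $X$ be a superior projective globally $F$-regular variety and let $U$ be a big open subset of its smooth locus. For every finite subscheme $\Sigma\subset\Aff^1$, every morphism $\Sigma\to U$ extends to a morphism $\Aff^1\to U$.
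\end{theorem}

In other words, $U(\KK[t])\to U(\KK[t]/I)$ is surjective for every non-zero ideal $I$. The hypothesis cannot be dropped: for toric varieties the conclusion holds if and only if $X$ is superior (Example \ref{exam:toric}).

We also obtain statements for birational models and for pairs. The second is a characteristic $p$ counterpart of the Campana rational connectedness theorem of \cite{CT26b}. Its multiplicities are allowed to be divisible by $p$.

\begin{theorem}\label{theo:images}
Let $X$ be a projective globally $F$-regular variety and let $X\dashrightarrow X'$ be a dominant rational map to a projective variety. Then every finite set of closed points of $X'$ lies in the image of a morphism $\PP^1\to X'$.
\end{theorem}

\begin{theorem}\label{theo:orbifold}
Let $X$ be a smooth projective variety and let $\Delta=\sum_i(1-\frac{1}{m_i})\Delta_i$, where the $\Delta_i$ are distinct prime divisors and the $m_i\geq 2$ are integers. Suppose $(X,\Delta)$ is globally $F$-regular. Then every non-empty finite set of closed points of $X\setminus\Supp\Delta$ lies in the image of a morphism $\alpha:\PP^1\to X$ such that the divisor $\alpha^*\Delta_i$ is divisible by $m_i$ for every $i$.
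\end{theorem}

These results fall short of \cite[Conjectures 6.4 and 6.6]{JLR26}, which predict complete free rational curves in the smooth locus. We do not control the point at infinity of our affine lines, and we do not show that they are free. Section \ref{sect:conjectures} explains how these two issues are related.

\subsection{Very free curves}
All four theorems come from one statement about very free curves of arbitrary genus (see Definition \ref{defi:veryfree}). It requires no Frobenius splitting and no assumption on the singularities.

\begin{theorem}\label{theo:general}
Let $V$ be a big open subset of a projective variety in characteristic $p$, and suppose that $V$ contains a very free curve of some genus. Let $\Sigma\subset\Aff^1$ be a finite subscheme and let $\tau:\Sigma\to V$ be a morphism that sends every non-reduced point of $\Sigma$ to the smooth locus. Then $\tau$ extends to a morphism $\Aff^1\to V$.
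\end{theorem}

The passage from very free curves of higher genus to rational curves in characteristic $p$ was studied in \cite{Gounelas16}, and the argument of \cite[Section 6]{JLR26} yields rational chain connectedness. By \cite[Theorem 1.7]{JLR25}, Theorem \ref{theo:general} also applies to every smooth Fano variety with semistable tangent bundle.

\subsection{Rational multisections}
Since we cannot deform rational curves, we impose the interpolation conditions before constructing them. We build the conditions into special fibers of an auxiliary fibration over $(\PP^1)^s$. It then suffices to find an affine line that is transverse to enough of these fibers.

\begin{theorem}\label{theo:multisection}
Let $W$ be a quasiprojective variety with a smooth morphism $\pi=(\pi_1,\ldots,\pi_s):W\to(\PP^1)^s$, where $s\geq1$, and let $T_\pi$ be the relative tangent bundle. Suppose there is a morphism $f:B\to W$ from a smooth projective curve such that $f^*T_\pi$ is globally generated and each $\pi_i\circ f$ is non-constant. Then there is a morphism $\alpha:\Aff^1\to W$ such that each $\pi_i\circ\alpha$ is non-constant and separable.
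\end{theorem}

The proof builds on the construction of rational curves from weighted jets in \cite{DGGSWX26}. That construction uses the divergence of the harmonic series, familiar from \cite{GG80,Demailly11}, to produce jets that are polynomial. \cite{CT26a,CT26b} use it over $\mathbb{C}$ to find affine lines in an open variety containing a complete curve of positive anticanonical degree. These works produce a non-constant curve, whereas we must also control its direction. The additional input is an upper bound for the height of every subvariety of the jet space (Proposition \ref{prop:heights}). It shows that few Taylor coefficients can vanish identically on our family of curves.

\subsection{Summary of paper}
Section \ref{sect:background} recalls the results we use. In Section \ref{sect:jets} we study heights on the space of jets along a complete curve and prove Theorem \ref{theo:multisection}. In Section \ref{sect:interpolation} we construct the auxiliary fibration and deduce Theorem \ref{theo:general}. Section \ref{sect:rationalcurves} contains the proofs of Theorems \ref{theo:main}--\ref{theo:orbifold} and a discussion of what remains open. Section \ref{sect:examples} gives two examples.

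\section{Background}\label{sect:background}

We work over an algebraically closed field $\KK$ of characteristic $p>0$. Varieties are integral, and points are closed unless we say otherwise. We write $V_{sm}$ for the smooth locus of a variety $V$. The slope of a vector bundle $Q$ on a curve is $\mu(Q)=\deg Q/\rk Q$.

\subsection{Very free curves}

\begin{definition}\label{defi:veryfree}
A morphism $u:C\to V$ from a smooth projective curve to a variety is \emph{very free} if its image lies in $V_{sm}$ and every non-zero quotient bundle of $u^*T_V$ has slope at least $2g(C)+1$.
\end{definition}

By \cite[Proposition 2.7]{JLR25}, a general deformation of a very free curve on a projective variety is very free and avoids any fixed closed subset of codimension at least $2$. These deformations cover a dense open subset.

\begin{lemma}\label{lemm:frobenius}
Let $u:C\to V$ be very free and let $u':C'\to V$ be its composition with the relative Frobenius $C'\to C$ of degree $q$. If $D$ is a divisor on $C'$ with $\deg D\leq q-2g(C)$, then $u'^*T_V(-D)$ is globally generated and has vanishing $H^1$.
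\end{lemma}

\begin{proof}
For $c,c'\in C$ there is no non-zero map $u^*T_V(-c-c')\to\omega_C$, by the slope condition. By Serre duality $u^*T_V(-c)$ is globally generated. Hence $u'^*T_V(-D)$ is a quotient of a direct sum of line bundles of degree $q-\deg D\geq 2g(C')$.
\end{proof}

\subsection{Deformations of maps}
We use the following standard estimate.

\begin{theorem}[{\cite[Theorem II.1.7]{Kollar96}}]\label{theo:deformation}
Let $\mathcal{C}\to T$ be a flat projective family of nodal curves over a smooth variety. Let $\mathcal{D}$ be a relative effective Cartier divisor contained in the smooth locus of $\mathcal{C}\to T$, with a morphism $\mathcal{D}\to W$ to a smooth quasiprojective variety. Let $\mathcal{H}\to T$ parametrize the morphisms $\mathcal{C}_t\to W$ that extend $\mathcal{D}_t\to W$. For a point $u\in\mathcal{H}$ over $t$, put $h^i=h^i(\mathcal{C}_t,u^*T_W(-\mathcal{D}_t))$.

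Then the tangent space to $\mathcal{H}_t$ at $u$ has dimension $h^0$, and every component of $\mathcal{H}$ through $u$ has dimension at least $\dim T+h^0-h^1$. If $h^1=0$, then $\mathcal{H}\to T$ is smooth at $u$.
\end{theorem}

\subsection{Globally $F$-regular varieties}
Let $X$ be a normal variety and $\Delta$ an effective $\mathbb{Q}$-divisor. As in \cite{SS10}, the pair $(X,\Delta)$ is \emph{globally $F$-regular} if for every effective divisor $G$ the map
\begin{equation*}
\OO_X\to F^e_*\OO_X(\lceil(p^e-1)\Delta\rceil+G)
\end{equation*}
splits for some $e>0$. We say that $X$ is globally $F$-regular if $(X,0)$ is. The following result is our source of very free curves.

\begin{theorem}[{\cite[Theorems 1.2 and 1.3]{JLR26}}]\label{theo:cover}
Let $X$ be a projective globally $F$-regular variety. There is a finite surjective purely inseparable morphism $Y\to X$ from a normal variety $Y$ that contains a very free curve. If $X$ is superior, then $X$ itself contains a very free curve.
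\end{theorem}

\section{Jets along a complete curve}\label{sect:jets}

In this section $W\subset\PP^N$ is a smooth locally closed subvariety and $f:B\to W$ is a non-constant morphism from a smooth projective curve. We put
\begin{equation*}
r=\dim W+1,\qquad H=f^*\OO(1),\qquad h=\deg H.
\end{equation*}
We also fix $d\geq 1$ such that the homogeneous ideal of the closure $\overline{W}$ is generated in degrees at most $d$.

\subsection{The space of jets}
The equations of $\overline{W}$ define a family of affine cones $\mathcal{Y}\to B$ inside the total space of $H^{\oplus N+1}$. The homogeneous coordinates of $f$ form a nowhere vanishing section $x_0:B\to\mathcal{Y}$. Along this section $\mathcal{Y}\to B$ is smooth of relative dimension $r$, and $\mathcal{E}=x_0^*T_{\mathcal{Y}/B}$ fits in an exact sequence
\begin{equation}\label{eq:euler}
0\to\OO_B\to\mathcal{E}\to f^*T_W\to 0.
\end{equation}

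Fix $k\geq1$. Let $J\to B$ be the scheme of relative $k$-jets of $\mathcal{Y}$ based at $x_0$. A point of $J$ over $b$ is a polynomial
\begin{equation*}
x(t)=x_0(b)+x_1t+\cdots+x_kt^k,\qquad x_j\in H_b^{\oplus N+1},
\end{equation*}
that satisfies the equations of $\overline{W}$ modulo $t^{k+1}$. Write $J=\Spec_B\mathcal{R}$. Rescaling $t$ defines a grading on $\mathcal{R}$, whose degrees we call weights. The $N+1$ entries of $x_j$ are global sections of $\mathcal{R}_j\otimes H$.

We need a second set of functions on $J$. Fix a filtration by subbundles
\begin{equation*}
\mathcal{E}=\mathcal{E}_0\supset\mathcal{E}_1\supset\cdots\supset\mathcal{E}_r=0
\end{equation*}
such that each $M_i=\mathcal{E}_{i-1}/\mathcal{E}_i$ is a line bundle. Regular functions $y_1,\ldots,y_r$ on a neighborhood of $x_0(b)$ in $\mathcal{Y}$ are \emph{adapted coordinates} if they vanish on $x_0(B)$ and if $dy_1,\ldots,dy_i$ is a local basis of $(\mathcal{E}/\mathcal{E}_i)^\vee$ for every $i$. Such functions exist for every $b$ and are relative \'etale coordinates. Writing
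\begin{equation*}
y_i(x(t))\equiv\sum_{j=1}^k y_{ij}t^j \pmod{t^{k+1}},
\end{equation*}
we see that near $b$ the algebra $\mathcal{R}$ is the polynomial ring over $\OO_B$ in the $rk$ variables $y_{ij}$, with $y_{ij}$ of weight $j$.

Order the pairs $(i,j)$ first by $j$ and then by $i$. Any other adapted coordinates are power series in $y_1,\ldots,y_r$ over $\OO_B$ with no constant term and triangular linear part. A change of coordinates therefore multiplies $y_{ij}$ by a transition function of $M_i$ and adds an element of the ideal generated by the earlier variables. Thus the variables preceding $y_{ij}$ generate a globally defined ideal $\mathcal{I}_{ij}\subset\mathcal{R}$, and $y_{ij}$ defines a global section
\begin{equation}\label{eq:yij}
y_{ij}\in H^0\big(B,(\mathcal{R}/\mathcal{I}_{ij})_j\otimes M_i\big).
\end{equation}

\subsection{Heights}
Let $P=\Proj_B\mathcal{R}$. This is a bundle of weighted projective spaces over $B$, of total dimension $rk$. The sheaf $\OO_P(k!)$ is invertible and relatively ample. Put $\xi=\frac{1}{k!}c_1(\OO_P(k!))$ and let $\ell$ be the class of a fiber of $P\to B$.

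A closed subvariety $Z\subset P$ is \emph{horizontal} if it dominates $B$. We write $\widehat{Z}=\Spec_B\mathcal{R}_Z\subset J$ for the integral cone over $Z$.

\begin{definition}
Let $Z\subset P$ be a horizontal subvariety of dimension $e$.
\begin{enumerate}
\item The \emph{height} of $Z$ is
\begin{equation*}
\hgt(Z)=-\frac{\xi^e\cdot Z}{\xi^{e-1}\cdot\ell\cdot Z}.
\end{equation*}
The denominator is positive because $\xi$ is relatively ample. We set $\hgt(\emptyset)=0$.
\item Let $M$ be a line bundle on $B$ and let $j\geq 1$. A \emph{form} on $Z$ of weight $j$ with values in $M$ is a non-zero rational section $\sigma$ of the pullback of $M$ to $\widehat{Z}$ that is homogeneous of weight $j$ and is integral over $\mathcal{R}_Z$ in every local trivialization of $M$. Its \emph{cost} is $c(\sigma)=\deg M/j$.
\end{enumerate}
\end{definition}

For example, every non-zero global section of $(\mathcal{R}_Z)_j\otimes M$ is a form. For any form $\sigma$, the power $\sigma^{k!}$ is a rational section of $\OO_Z(k!)^{\otimes j}\otimes M^{\otimes k!}$. Its local expressions are integral over $\OO_Z$, as one sees by taking the weight $0$ part of an integral equation. So this section is regular on the normalization of $Z$, and its divisor is an effective cycle on $Z$. Dividing by $k!$ gives an effective $\mathbb{Q}$-cycle $\dv(\sigma)$ with numerical class
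\begin{equation}\label{eq:class}
\dv(\sigma)\equiv(j\xi+(\deg M)\ell)\cdot Z.
\end{equation}

The next lemma is the usual induction step for heights, as in the theory of successive minima \cite{Zhang95}.

\begin{lemma}\label{lemm:cut}
Let $\sigma$ be a form on a horizontal subvariety $Z$. Then
\begin{equation*}
\hgt(Z)\leq\hgt(Z')+c(\sigma),
\end{equation*}
where $Z'=\emptyset$ if $\dim Z=1$, and $Z'$ is a suitable horizontal component of $\dv(\sigma)$ if $\dim Z\geq2$. Equality holds if the support of $\dv(\sigma)$ is $Z'$.
\end{lemma}

\begin{proof}
Put $e=\dim Z$ and $D=\dv(\sigma)$. If $e=1$, then \eqref{eq:class} gives
\begin{equation*}
0\leq\deg D=j(\ell\cdot Z)\big(c(\sigma)-\hgt(Z)\big),
\end{equation*}
which proves both assertions.

Suppose $e\geq 2$. Since $\ell^2=0$, \eqref{eq:class} gives $\xi^{e-2}\cdot\ell\cdot D=j\,\xi^{e-1}\cdot\ell\cdot Z>0$ and
\begin{equation*}
-\frac{\xi^{e-1}\cdot D}{\xi^{e-2}\cdot\ell\cdot D}=\hgt(Z)-c(\sigma).
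\end{equation*}
A component of $D$ contained in a fiber has positive degree against $\xi^{e-1}$ and contributes nothing to the denominator. Discarding such components can only increase the left side. What remains is a weighted average of the heights of the horizontal components, and we take $Z'$ to be one of largest height. If $D$ has only one component then nothing was discarded and equality holds.
\end{proof}

We say that $Z'$ is obtained by \emph{cutting} $Z$ by $\sigma$. Cutting by the sections \eqref{eq:yij} computes the height of $P$ and bounds the height of each of its horizontal subvarieties.

\begin{proposition}\label{prop:heights}
With notation as above:
\begin{enumerate}
\item We have $\displaystyle\hgt(P)=\sum_{i=1}^r\sum_{j=1}^k\frac{\deg M_i}{j}$.
\item Suppose that $\deg M_i\geq0$ for every $i$, and fix adapted coordinates over some non-empty open subset of $B$. Let $Z$ be a horizontal subvariety, and let $\Lambda$ be a set of pairs $(i,j)$ such that $y_{ij}$ vanishes identically on $\widehat{Z}$ over this open subset. Then
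\begin{equation*}
\hgt(Z)\leq\hgt(P)-\sum_{(i,j)\in\Lambda}\frac{\deg M_i}{j}.
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The ideals $\mathcal{I}_{ij}$ define a flag of weighted projective subbundles of $P$. On the member defined by $\mathcal{I}_{ij}$, the section \eqref{eq:yij} is a form of cost $\deg M_i/j$. Its zero locus is the next member of the flag, or is empty at the last step. We conclude by the equality case of Lemma \ref{lemm:cut}.

(2) Let $(i,j)$ be the first pair such that $y_{ij}$ does not vanish on $\widehat{Z}$. Then $\mathcal{I}_{ij}$ vanishes on all of $\widehat{Z}$, so \eqref{eq:yij} restricts to a form on $Z$ of cost $\deg M_i/j$. Cut $Z$ by this form and repeat until we reach the empty set. The pairs used increase strictly, because $y_{ij}$ and all earlier variables vanish after the cut. None of them lies in $\Lambda$. By Lemma \ref{lemm:cut} and the assumption on the degrees,
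\begin{equation*}
\hgt(Z)\leq\sum_{(i,j)\notin\Lambda}\frac{\deg M_i}{j}.
\end{equation*}
Now apply (1).
\end{proof}

\subsection{Rational multisections}
We next show that a subvariety with no forms of small cost parametrizes affine lines in $W$.

\begin{lemma}\label{lemm:polynomial}
Suppose that $k=dm$ for a positive integer $m$. Let $Z\subset P$ be a horizontal subvariety that carries no form of cost at most $h/m$. Then for a general point $x(t)$ of $\widehat{Z}$, the formula $t\mapsto[x(t)]$ defines a morphism $\Aff^1\to W$.
\end{lemma}

\begin{proof}
An entry of $x_j$ that does not vanish on $\widehat{Z}$ is a form of cost $h/j$. Hence $x_j=0$ on $\widehat{Z}$ for $j\geq m$. Let $G$ be an equation of $\overline{W}$ of degree at most $d$. Then $G(x(t))$ has degree less than $k$ in $t$ and vanishes modulo $t^{k+1}$, so it is zero. Thus $x(t)$ takes values in the affine cone over $\overline{W}$.

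It remains to avoid the vertex and the boundary. Choose homogeneous polynomials $G_1,\ldots,G_a$ of positive degree whose common zero locus in $\PP^N$ is $\overline{W}\setminus W$. After trivializing $H$ at the generic point of $B$, we regard the $G_i(x(t))$ as polynomials in $t$ over the function field $\KK(\widehat{Z})$. Their constant terms $G_i(x_0)$ have no common zero on $B$, since $f(B)\subset W$. So their greatest common divisor can be written uniquely as
\begin{equation*}
\Pi(t)=1+\sigma_1t+\sigma_2t^2+\cdots\in\KK(\widehat{Z})[t].
\end{equation*}
It is independent of the trivialization. By uniqueness, $\sigma_j$ is homogeneous of weight $j$.

Given $b\in B$, trivialize $H$ near $b$ and choose $i$ such that $G_i(x_0)$ is a unit there. The polynomial $G_i(x(t))/G_i(x_0)$ has constant term $1$ and coefficients in $\mathcal{R}_Z$. The reciprocals of its roots are therefore integral over $\mathcal{R}_Z$ near $b$. Since $\Pi$ divides this polynomial, each $\sigma_j$ is integral over $\mathcal{R}_Z$ near $b$. Consequently a non-zero $\sigma_j$ would be a form with values in $\OO_B$, and would have cost $0$.

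We conclude that $\Pi=1$, so the $G_i(x(t))$ generate the unit ideal of $\KK(\widehat{Z})[t]$. The same holds in $\KK[t]$ after specializing to a general point of $\widehat{Z}$. For such a point $x(t)$ never vanishes and $[x(t)]$ never lies in $\overline{W}\setminus W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:multisection}:]
Embed $W$ in $\PP^N$ and use the notation above. We first choose the filtration of $\mathcal{E}$. Since $\pi$ is smooth, \eqref{eq:euler} gives a surjection
\begin{equation*}
\mathcal{E}\to\bigoplus_{i=1}^s(\pi_i\circ f)^*T_{\PP^1}.
\end{equation*}
For $i\leq s$ let $\mathcal{E}_i$ be the kernel of the map to the first $i$ summands. Then $M_i=(\pi_i\circ f)^*T_{\PP^1}$ has positive degree. The bundle $\mathcal{E}_s/\OO_B=f^*T_\pi$ is globally generated. Choose global sections that form a basis at the generic point, and filter this bundle by the saturations of their successive spans. Each graded piece has a non-zero section. Taking $M_r=\OO_B$, we obtain a filtration of $\mathcal{E}$ with $\deg M_i\geq0$ for all $i$.

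Let $z$ be the affine coordinate on $\PP^1$. Over a suitable open subset of $B$ we can choose adapted coordinates with
\begin{equation*}
y_i=z\circ\pi_i-z\circ\pi_i\circ f\qquad(1\leq i\leq s),
\end{equation*}
where the two terms are pulled back to $\mathcal{Y}$ from $W$ and from $B$ respectively.

Choose $m$ so large that $k=dm$ satisfies
\begin{equation}\label{eq:harmonic}
\sum_{j\leq k,\ p\nmid j}\frac1j>rdh.
\end{equation}
Starting from $P$, cut by forms of cost at most $h/m$ for as long as possible. There are at most $\dim P=rk$ steps, so by Lemma \ref{lemm:cut} the result $Z$ satisfies
\begin{equation}\label{eq:lower}
\hgt(Z)\geq\hgt(P)-rk\cdot\frac{h}{m}=\hgt(P)-rdh.
\end{equation}
The right side is positive by Proposition \ref{prop:heights}.(1) and \eqref{eq:harmonic}. Thus $Z$ is non-empty, and it carries no form of cost at most $h/m$. By Lemma \ref{lemm:polynomial}, a general point of $\widehat{Z}$ defines a morphism $\alpha:\Aff^1\to W$.

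Fix $i\leq s$, and suppose that $y_{ij}$ vanishes on $\widehat{Z}$ for every $j\leq k$ prime to $p$. Since $\deg M_i\geq1$, Proposition \ref{prop:heights}.(2) and \eqref{eq:harmonic} give $\hgt(Z)<\hgt(P)-rdh$. This contradicts \eqref{eq:lower}. Hence for some $j$ prime to $p$ the coefficient of $t^j$ in the Taylor expansion of $z\circ\pi_i\circ\alpha$ is non-zero. So $\pi_i\circ\alpha$ has non-zero derivative, as required.
\end{proof}

\section{Interpolation by affine lines}\label{sect:interpolation}

We prove Theorem \ref{theo:general} in two stages. We first treat jets based on a very free curve in a smooth variety, and then reduce to this case.

\subsection{Jets on a very free curve}
The following proof scales the given jets down to constant jets and recovers them at the end by reparametrizing. The same device is used for very free rational curves in \cite[Corollary 1.3]{XX26}.

\begin{proposition}\label{prop:interpolation}
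Let $W$ be a smooth quasiprojective variety and let $u:C\to W$ be very free. Let $\Sigma\subset\Aff^1$ be a finite subscheme with support $\{t_1,\ldots,t_s\}$ and let $\tau:\Sigma\to W$ be a morphism. Suppose there are distinct points $c_1,\ldots,c_s\in C$ with $u(c_i)=\tau(t_i)$. Then $\tau$ extends to a morphism $\Aff^1\to W$.
\end{proposition}

\begin{proof}
We may assume $s\geq1$. Since $W$ is smooth, we may enlarge $\Sigma$ so that it has the same length $\nu$ at every $t_i$. Using the coordinate $z=t-t_i$, we regard $\tau$ as a collection of morphisms
\begin{equation*}
\tau_i:\Spec\KK[z]/(z^\nu)\to W.
\end{equation*}

\emph{Step 1: a complete curve with the given jets.}
Put $e=2g(C)+1$ and precompose $u$ with a relative Frobenius of degree at least $5\nu es+2g(C)$. Then $u$ is constant on each subscheme $5\nu e\,c_i$. By Lemma \ref{lemm:frobenius}, the bundle $u^*T_W(-5\nu e\sum_i c_i)$ is globally generated and has vanishing $H^1$. Since $|ec_i|$ is basepoint free, there are morphisms $\phi_i:C\to\PP^1$ with $\phi_i^*[0]=ec_i$.

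For $(\epsilon,a_1,\ldots,a_5)\in\Aff^6$ define
\begin{equation*}
\psi(z)=\epsilon\prod_{j=1}^5(z-a_j),\qquad A=\nu\sum_{j=1}^5[a_j],\qquad D_i=\phi_i^*A.
\end{equation*}
The $D_i$ form relative effective Cartier divisors over $\Aff^6$, and they are pairwise disjoint over a neighborhood of the origin. On $D_i$ the function $\psi\circ\phi_i$ is regular and its $\nu$th power is zero. We therefore have a family of morphisms
\begin{equation*}
\tau_i\circ\psi\circ\phi_i:D_i\to W.
\end{equation*}
At the origin these are the restrictions of $u$ to the subschemes $5\nu e\,c_i$.

By Theorem \ref{theo:deformation}, $u$ deforms along with them. Global generation together with the vanishing of $H^1$ is an open condition. After replacing $u$ by a general such deformation, we may thus assume that:
\begin{itemize}
\item $\epsilon\neq0$, the $a_j$ are distinct, and the $D_i$ are pairwise disjoint;
\item $u|_{D_i}=\tau_i\circ\psi\circ\phi_i$ for every $i$; and
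\item $u^*T_W(-\sum_iD_i)$ is globally generated.
\end{itemize}

\emph{Step 2: the auxiliary fibration.}
Let $\Theta_i\subset(\PP^1)^s$ be the pullback of $A$ under the $i$th projection $\mathrm{pr}_i$. Let $G\subset(\PP^1)^s$ be the complement of the intersections $\Theta_i\cap\Theta_{i'}$ for $i\neq i'$, and put $\Theta=\sum_i\Theta_i|_G$. The maps $\tau_i\circ\psi\circ\mathrm{pr}_i$ define a morphism $\Theta\to W$. Let $\Gamma\subset W\times G$ be its graph. Blow up $\Gamma$, and let $W'$ be the open subset of the blow-up on which the exceptional divisor equals the pullback of $\Theta$. Write $\pi:W'\to G$ and $\beta:W'\to W$ for the projections. By construction the scheme $\pi^{-1}(\Theta)$ maps into $\Gamma$.

Near a point of $\Gamma$, its ideal is generated by a local equation $\theta$ of $\Theta$ and by \'etale coordinates $w_1,\ldots,w_n$ on $W\times G$ relative to $G$. There $W'$ is obtained by adjoining the functions $w_j/\theta$, and these are \'etale coordinates on $W'$ relative to $G$. Thus $\pi$ is smooth and
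\begin{equation*}
T_\pi\cong\beta^*T_W\otimes\pi^*\OO_G(-\Theta).
\end{equation*}

The morphism $(u,\phi_1,\ldots,\phi_s)$ takes values in $W\times G$ because the $D_i$ are disjoint. The scheme-theoretic preimages of $\Theta$ and of $\Gamma$ in $C$ both equal $\sum_iD_i$. So this morphism lifts to $f:C\to W'$, and $f^*T_\pi\cong u^*T_W(-\sum_iD_i)$ is globally generated. Theorem \ref{theo:multisection} now gives $\alpha':\Aff^1\to W'$ such that each $\rho_i=\mathrm{pr}_i\circ\pi\circ\alpha'$ is non-constant and separable. Put $\alpha=\beta\circ\alpha'$. Then
\begin{equation}\label{eq:matching}
\alpha=\tau_i\circ\psi\circ\rho_i\quad\text{on the subscheme }\rho_i^*A\subset\Aff^1.
\end{equation}

\emph{Step 3: reparametrization.}
Extend $\rho_i$ to a morphism $\PP^1\to\PP^1$, say of degree $\delta$. At least four of its fibers over $a_1,\ldots,a_5$ lie in $\Aff^1$. A fiber with no unramified point contributes at least $\delta/2$ to the degree of the ramification divisor. Since this degree is $2\delta-2$, there is a point $t_i'\in\Aff^1$ over some $a_j$ at which $\rho_i$ is unramified.

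The function $\psi\circ\rho_i$ is a local coordinate at $t_i'$, so it induces an isomorphism from $\nu[t_i']$ to $\Spec\KK[z]/(z^\nu)\cong\nu[t_i]$. By the Chinese remainder theorem there is a morphism $\eta:\Aff^1\to\Aff^1$ that restricts to the inverse isomorphism on every $\nu[t_i]$. By \eqref{eq:matching}, $\alpha\circ\eta$ extends $\tau$.
\end{proof}

\subsection{Very free curves through given points}
To handle singular points we use a form of N\'eron smoothening. The computation is the one in \cite[Lemma 3.3]{XX26}.

\begin{lemma}\label{lemm:smoothening}
Let $V$ be a quasiprojective variety and let $u:C\to V$ be a morphism from a smooth projective curve whose image meets $V_{sm}$. There is a smooth quasiprojective variety $W$ with a morphism $W\to V$ such that $u$ lifts to $W$ and the preimage of $V_{sm}$ is isomorphic over $V$ to $V_{sm}\times\PP^3$.
\end{lemma}

\begin{proof}
Embed $C$ in $\PP^3$ and identify it with its graph in $V_1=V\times\PP^3$. Let $I$ be its ideal sheaf. The torsion of the $\OO_C$-module $I/I^2$ is supported at singular points of $V_1$. Choose an effective divisor $A$ on $C$, supported at such points, whose ideal annihilates this torsion. Blow up $V_1$ along the subscheme $A$.

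Locally the ideal of $A$ in $V_1$ is $(I,\lambda)$ for some function $\lambda$. The strict transform of $C$ is isomorphic to $C$ and lies in the chart with ring $\OO_{V_1}[I/\lambda]$, where its ideal $I'$ is generated by $I/\lambda$. Division by $\lambda$ gives a surjection $I/I^2\to I'/I'^2$. If $a\in I$ represents a torsion element then $\lambda a\in I^2$, and so $a/\lambda=\lambda a/\lambda^2\in I'^2$. Thus $I'/I'^2$ is locally generated by $\dim V_1-1$ elements. As $C$ is smooth, the blow-up is smooth along $C$. We let $W$ be its smooth locus.
\end{proof}

The next lemma is a version of the comb smoothing argument of \cite{KMM92} in which the teeth have higher genus.

\begin{lemma}\label{lemm:comb}
Let $u:C\to W$ be a morphism from a smooth projective curve to a smooth quasiprojective variety, and let $c_1,\ldots,c_s\in C$ be distinct points. Suppose that for infinitely many $c\in C$ the point $u(c)$ lies on a very free curve in $W$. Then there are a very free curve $u':C'\to W$ and distinct points $c_i'\in C'$ with $u'(c_i')=u(c_i)$.
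\end{lemma}

\begin{proof}
After adding points we may assume $s\geq2$. Put $D=\sum_ic_i$ and $\delta=h^1(C,u^*T_W(-D))$. Choose distinct points $b_0,\ldots,b_\delta\in C\setminus D$ and very free curves $u_j:T_j\to W$ with points $o_j\in T_j$ such that $u_j(o_j)=u(b_j)$. By Lemma \ref{lemm:frobenius}, after precomposing the $u_j$ with Frobenius morphisms we can find reduced divisors $L_j\subset T_j\setminus\{o_j\}$ with
\begin{equation*}
\deg L_j=g(T_j)+g(C)+\delta+2,\qquad H^1(T_j,u_j^*T_W(-o_j-L_j))=0.
\end{equation*}
Glue $o_j$ to $b_j$ to obtain a nodal curve $C_0$ with a morphism $v_0:C_0\to W$, and put $L=\sum_jL_j$. Restriction to $C$ shows that
\begin{equation*}
h^1(C_0,v_0^*T_W(-D-L))=\delta.
\end{equation*}

The pointed curve $(C_0,D+L)$ is stable. Let $T$ be an \'etale chart at this curve of the moduli stack of stable pointed curves. It is smooth, and the locus where all the nodes persist has codimension $\delta+1$. Apply Theorem \ref{theo:deformation} to the universal family, keeping the images of all marked points fixed. A component of the space of maps through $v_0$ has image of codimension at most $\delta$ in $T$. At least one node is therefore smoothed in its general member $v_1:C_1\to W$. We keep the names $D$ and $L$ for the marked points of $C_1$. By semicontinuity $h^1(C_1,v_1^*T_W(-D-L))\leq\delta$.

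Let $I\neq\emptyset$ index the smoothed nodes. The component $C'$ of $C_1$ containing $D$ is smooth of genus $g'=g(C)+\sum_{j\in I}g(T_j)$. It carries $\sum_{j\in I}\deg L_j\geq g'+\delta+2$ points of $L$. Put $u'=v_1|_{C'}$ and let $Q$ be a non-zero quotient bundle of $u'^*T_W$. Since $H^1$ is right exact on curves, Riemann--Roch gives
\begin{equation*}
\delta\geq h^1(C',Q(-D-L))\geq\rk(Q)\big(2g'+\delta+1-\mu(Q)\big).
\end{equation*}
Hence $\mu(Q)\geq2g'+1$, and $u'$ is very free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:general}:]
We may assume $\dim V\geq1$. Let $\overline{V}$ be the projective variety containing $V$ as a big open subset, and let $t_1,\ldots,t_s$ be the points of $\Sigma$. The very free curves in $V$ cover a dense open subset $V^\circ\subset V_{sm}$.

Blow up $\overline{V}$ at the points $\tau(t_i)$ and at one point of $V^\circ$. A general complete intersection curve of very ample divisors on the blow-up is irreducible and meets every exceptional divisor. It avoids the preimage of $\overline{V}\setminus V$, which has codimension at least $2$. Its image is thus a complete curve in $V$ that contains every $\tau(t_i)$ and meets $V^\circ$. Take a finite cover of its normalization with at least $s$ points over each $\tau(t_i)$. We obtain a morphism $u:C\to V$ from a smooth projective curve and distinct points $c_i$ with $u(c_i)=\tau(t_i)$.

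Let $W\to V$ and the lift $\widetilde{u}:C\to W$ be as in Lemma \ref{lemm:smoothening}. Then $\tau$ lifts to a morphism $\widetilde{\tau}:\Sigma\to W$ with $\widetilde{\tau}(t_i)=\widetilde{u}(c_i)$. This is clear at the reduced points of $\Sigma$. The other points map to $V_{sm}$, and there we use a constant map to the factor $\PP^3$.

Every point of $V^\circ\times\PP^3\subset W$ lies on a very free curve in $W$. Indeed, we can pair a very free curve $T\to V$ with a morphism $T\to\PP^3$ of degree at least $2g(T)+1$. The latter is very free by the Euler sequence, and we can translate it by an automorphism of $\PP^3$. Lemma \ref{lemm:comb} therefore applies to $\widetilde{u}$. Proposition \ref{prop:interpolation} then extends $\widetilde{\tau}$ to $\Aff^1\to W$, and we compose with $W\to V$.
\end{proof}

\section{Rational curves on globally $F$-regular varieties}\label{sect:rationalcurves}

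\subsection{Prescribed points and jets}
We can now prove the first three results of the introduction.

\begin{proof}[Proof of Theorem \ref{theo:main}:]
Let $Y\to X$ be the cover of Theorem \ref{theo:cover} and let $V\subset Y$ be the preimage of $U$. Since the cover is finite, $V$ is a big open subset of $Y$. It therefore contains a general deformation of a very free curve in $Y$. Lift the points of $S$ to $V$ and apply Theorem \ref{theo:general} with $\Sigma$ reduced. The composition $\Aff^1\to V\to U$ passes through $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:jets}:]
By Theorem \ref{theo:cover}, $X$ contains a very free curve. A general deformation of it lies in $U$, so Theorem \ref{theo:general} applies with $V=U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:images}:]
Let $Y\to X$ be as in Theorem \ref{theo:cover} and let $V\subset Y\times X'$ be the closure of the graph of $Y\dashrightarrow X'$. Since $Y$ is normal, $V\to Y$ is an isomorphism over a big open subset. Hence the projective variety $V$ contains a very free curve. The projection $V\to X'$ is surjective. We lift the given points to $V$, apply Theorem \ref{theo:general}, and extend the resulting morphism $\Aff^1\to X'$ to $\PP^1$.
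\end{proof}

\begin{remark}
A very free curve remains very free over any algebraically closed extension of $\KK$, so the same conclusions hold over an uncountable one. Since rational curves form countably many families, $X$ and $X'$ are rationally connected in the usual sense that one family of rational curves has a dominant two-point evaluation map.
\end{remark}

\subsection{Orbifolds}
Theorem \ref{theo:orbifold} concerns smooth varieties, but we prove it by applying Theorem \ref{theo:main} to the smooth locus of a singular cone. We use Demazure's construction \cite{Demazure88}. The $F$-regularity computation goes back to \cite{Watanabe91}; we include it for completeness.

\begin{proof}[Proof of Theorem \ref{theo:orbifold}:]
We may assume $\dim X\geq1$. Choose an effective divisor $A$ containing no $\Delta_i$ such that $D=A+\sum_i\frac{1}{m_i}\Delta_i$ is ample. The ring
\begin{equation*}
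R=\bigoplus_{j\geq0}H^0(X,\lfloor jD\rfloor)\,T^j\subset\KK(X)[T]
\end{equation*}
is normal and finitely generated, and $\Proj R=X$.

We first check that $R$ is strongly $F$-regular. Let $cT^j\in R$ be a non-zero homogeneous element and consider the effective divisor $G=\dv(c)+\lceil jD\rceil$. For some $q=p^e$ there is a map
\begin{equation*}
\varphi:F^e_*\OO_X(\lceil(q-1)\Delta\rceil+G)\to\OO_X
\end{equation*}
with $\varphi(1)=1$. We extend it to the function field. For $n\in\mathbb{Z}$ the fractional part of $nD$ is at most $\Delta$, and $\lfloor q\Delta\rfloor\leq\lceil(q-1)\Delta\rceil$. Therefore
\begin{equation*}
\lfloor(qn+j)D\rfloor+\dv(c)\leq q\lfloor nD\rfloor+\lceil(q-1)\Delta\rceil+G.
\end{equation*}
It follows that the rule $aT^{qn+j}\mapsto\varphi(a/c)T^n$, extended by zero in the other degrees, defines an $R$-linear map $F^e_*R\to R$. It sends $cT^j$ to $1$. We may choose $cT^j$ so that $R[(cT^j)^{-1}]$ is regular, and then this one splitting implies strong $F$-regularity by \cite[Theorem 3.3]{HH89}.

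Let $X'=\Proj R[z]$ with $\deg z=1$. A sufficiently divisible Veronese subring of $R[z]$ is a section ring of $X'$. It is a direct summand of $R[z]$ and so is strongly $F$-regular. By \cite[Proposition 5.3]{SS10}, $X'$ is globally $F$-regular.

Away from the vertex there is a projection $\rho$ from $X'$ to $X$, which is an $\Aff^1$-bundle over $X\setminus\Supp\Delta$. Let $U\subset X'_{sm}$ be the complement of the vertex and of $\{z=0\}\cap\rho^{-1}(\Supp\Delta)$. This is a big open subset of $X'$ containing $\rho^{-1}(X\setminus\Supp\Delta)$. Let $\OO$ be the local ring of $X$ at the generic point of $\Delta_i$, with uniformizer $\lambda$. Over $\Spec\OO$, the complement of the vertex in $\{z\neq0\}=\Spec R$ has coordinate ring
\begin{equation*}
\bigoplus_{j\in\mathbb{Z}}\lambda^{-\lfloor j/m_i\rfloor}\OO\,T^j=\OO[T,w^{\pm1}]/(T^{m_i}-\lambda w).
\end{equation*}
The fibers of $\rho$ are curves, so every component of $\rho^*\Delta_i$ dominates $\Delta_i$. Hence on the smooth variety $U$ we have $\rho^*\Delta_i=m_iE_i$ for an effective Cartier divisor $E_i$.

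Lift the given points to $U$ and apply Theorem \ref{theo:main}. Composing with $\rho$ gives a morphism $\PP^1\to X$ through these points whose contact orders with $\Delta_i$ at the points of $\Aff^1$ are divisible by $m_i$. Precomposing with $t\mapsto t^{\prod_im_i}$ gives the same divisibility at infinity.
\end{proof}

\subsection{Stronger conjectures}\label{sect:conjectures}
\cite[Conjecture 6.4]{JLR26} predicts that a superior globally $F$-regular variety has a very free rational curve in its smooth locus. \cite[Conjecture 6.6]{JLR26} predicts that every projective globally $F$-regular variety is freely rationally connected. We prove neither. In particular, although Theorem \ref{theo:jets} realizes every jet, the map from a family of affine lines to the space of jets could be inseparable.

For the first conjecture it would be enough to control the point at infinity.

\begin{question}\label{ques:complete}
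In Proposition \ref{prop:interpolation}, can $\tau$ always be extended to a morphism $\PP^1\to W$?
\end{question}

Indeed, let $X$ be superior of dimension $n$ and let $W$ be the total space of $T_{X_{sm}}^{\oplus n}$. Take a very free curve $u:C\to X$ and distinct points $c_1,c_2\in C$. There are $n$ sections of $u^*T_X$ that vanish at $c_1$ and form a basis at $c_2$. They define a curve in $W$, which is very free because $T_W$ restricts to an extension of $u^*T_X$ by $u^*T_X^{\oplus n}$. A complete rational curve in $W$ through the images of $c_1$ and $c_2$ would give a morphism $\alpha:\PP^1\to X_{sm}$ such that $\alpha^*T_X(-1)$ is generically generated by global sections. Then $\alpha^*T_X$ would be ample.

\section{Examples}\label{sect:examples}

We close with two examples concerning the hypotheses of the main results. The first shows that the conclusion of Theorem \ref{theo:main} does not follow from rational connectedness, even together with a Frobenius splitting and canonical singularities.

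\begin{example}\label{exam:split}
Suppose $p>2$ and let $E$ be an ordinary elliptic curve. Let $X$ be the quotient of $E\times\PP^1$ by the involution $(x,z)\mapsto(-x,-z)$. The involution has eight fixed points, which give eight $A_1$ singularities. Since $E\times\PP^1$ is globally $F$-split and the quotient map has degree prime to $p$, the surface $X$ is globally $F$-split. It is rational because it has a fibration over $E/\{\pm1\}\cong\PP^1$ with general fiber $\PP^1$.

The quotient map is \'etale over $X_{sm}$, and $\Aff^1$ has no connected \'etale double cover in odd characteristic. So every morphism $\Aff^1\to X_{sm}$ lifts to $E\times\PP^1$, where its projection to $E$ is constant. Thus no affine line in $X_{sm}$ joins points of two different fibers.
\end{example}

The second example shows that Theorem \ref{theo:jets} characterizes the superior toric varieties.

\begin{example}\label{exam:toric}
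Let $X$ be a normal projective toric variety with cocharacter lattice $N$, and suppose that $X$ is not superior. By \cite[Theorem 1.3 and Proposition 7.1]{JLR26}, the primitive ray generators $v_\rho$ do not span $N\otimes\mathbb{F}_p$. For instance, $X$ could be the cubic surface $xyz=w^3$ in characteristic $3$.

Choose $m\in N^\vee\setminus pN^\vee$ such that every $\langle m,v_\rho\rangle$ is divisible by $p$. On $X_{sm}$ the divisor of the character $\chi^m$ is $p$ times a Cartier divisor. If $\alpha:\Aff^1\to X_{sm}$ meets the torus, then all zeros and poles of $\chi^m\circ\alpha$ on $\Aff^1$ have order divisible by $p$, so this function is a $p$th power. The derivative of $\alpha$ is therefore annihilated by the form $d\chi^m$, which vanishes nowhere on the torus. Hence a general tangent vector to $X$ is not the derivative of any affine line in $X_{sm}$, although by Theorem \ref{theo:main} such lines pass through every finite set of smooth points.
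\end{example}

\end{document}
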